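\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\ft}{\mathfrak t}
\newcommand{\pr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Fix}{Fix}

\title[Negatively curved bundles]{Negatively curved bundles which are not topologically trivial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Farrell and Gogolev conjectured that a bundle of closed negatively curved manifolds over a simply connected base is topologically trivial. We give counterexamples over spheres, with curvature arbitrarily close to $-1$ and of infinite order as topological bundles.

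They come from a family of diffeomorphisms of the boundary of a handlebody. We write this family down after stabilizing the boundary. The obstruction to removing the stabilization belongs to stable $h$-cobordism theory. Rationally it is a homology class, and it lies in a degree where there is no homology.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and outline}

A smooth bundle $E\to B$ with closed fibers is \emph{negatively curved} if its fibers carry a continuous family of Riemannian metrics of negative sectional curvature. When $B$ is simply connected such a bundle is rigid in several ways. It is fiber homotopically trivial, and Farrell and Gogolev \cite{FG} proved that the bundle of unit tangent bundles of its fibers is topologically trivial. They conjectured \cite[\S1]{FG} that $E\to B$ itself is topologically trivial.

The corresponding smooth statement is false. Farrell and Ontaneda \cite{FO} found smoothly nontrivial negatively curved bundles over spheres, and Bustamante, Farrell and Jiang \cite{BFJ} found some of infinite order. These are exotic smooth structures on a product bundle, so they agree with the conjecture. On the other hand, Budney and Gabai \cite{BG2} constructed many topologically nontrivial bundles with hyperbolic fiber, but their construction does not provide fiberwise metrics of negative curvature.

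We disprove the conjecture. The method resembles the treatment of exotic bundles by Goette, Igusa and Williams \cite{GIW}. They stabilize the fiber, measure what is left by the stable $h$-cobordism space, and identify the result rationally with a homology class. This reduces existence questions to embedded local models and a count of degrees. We use a different stabilization, connected sum with $S^p\times S^p$. The class in \cite{GIW} lies in the homology of the total space. Ours lies in cyclic homology, that is, in the equivariant homology of a free loop space.

\subsection{Main results}

\begin{thmA}
Let $n\ge 11$ with $n\equiv3\pmod 8$ and let $\epsilon>0$. There are a closed hyperbolic $n$-manifold $M$ and a smooth bundle $M\to E\to S^{n-3}$ such that
\begin{enumerate}
\item the fibers have a smooth family of metrics with all sectional curvatures in $[-1-\epsilon,-1+\epsilon]$,
\item the class of $E$ in $\pi_{n-3}B\Homeo(M)$ has infinite order.
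\end{enumerate}
\end{thmA}

We do not decide the conjecture in the remaining fiber dimensions, or over bases of dimension less than $n-3$.

To obtain $E$ we cut a convex handlebody out of $M$ and glue it back by a family of diffeomorphisms of its boundary. If the handlebody is thick enough, any such family can be used without losing negative curvature. The difficulty is to find a family which does not extend over the handlebody, even topologically.

\begin{thmB}
Let $n$ be as above, let $C$ be the boundary connected sum of two copies of $S^1\times D^{n-1}$ and let $N=\partial C$. There is an element $\phi\in\pi_{n-3}\Diff(N)$ no nonzero multiple of which is homotopic, as a family of maps $N\to N$, to the restriction of an element of $\pi_{n-3}\Homeo(C)$.
\end{thmB}

\subsection{Outline of paper}

Section \ref{sec1} constructs $\phi$. It has four parts.

(\ref{s11}) \emph{Derivations.} Families of self-maps of a punctured copy of $N$, and of its stabilization, are described rationally by derivations of a free algebra.

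(\ref{s12}) \emph{Barbells.} These are the local models. We compute their derivations.

(\ref{s13}) \emph{The stable family.} We write down a derivation $\delta_J$ which involves only $N$, and express it through commutators of barbells in the stabilization.

(\ref{s14}) \emph{Destabilization.} The stable $h$-cobordism obstruction vanishes, so a multiple of $\delta_J$ is realized on $N$ itself.

In Section \ref{sec2} we attach linking numbers to a family of self-maps of $N$ (Section \ref{s21}). We show that they satisfy an identity when the family extends over $C$, and that $\phi$ violates it (Section \ref{s22}). This proves Theorem B. Section \ref{s23} constructs the metrics and Section \ref{s24} proves Theorem A.

\subsection{Acknowledgments}

Several ideas are borrowed. The gluing of metrics is due to Farrell and Jones \cite{FJ}, and in families to Farrell and Ontaneda \cite{FO}. Barbells are due to Budney and Gabai \cite{BG1,BG2}. Comparing diffeomorphism groups before and after adding copies of $S^p\times S^p$ goes back to Weiss \cite{Wei} and Kupers \cite{Kup}. The calculus of derivations is that of Kontsevich \cite{Kon} and Berglund--Madsen \cite{BM}. The invariant in Section \ref{s22} was suggested by Watanabe's theta graph invariant \cite{Wat} and by the collinearity invariant of \cite{BCSS}.

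\section{Families of diffeomorphisms}\label{sec1}

Throughout the paper $p\ge5$ is congruent to $1$ modulo $4$, and
\[
m=2p,\qquad n=m+1,\qquad k=m-2=n-3 .
\]
Homology and cohomology have rational coefficients.

\subsection{Derivations}\label{s11}

\subsubsection{The manifolds}

Let $K$ be the graph with vertices $A,B,O_1,O_2,O_3$ and edges $x_i$ from $A$ to $O_i$ and $z_i$ from $B$ to $O_i$. Its fundamental group $\Pi$ is free of rank two. We regard $C$ as an orientable thickening of $K$. Then $N$ consists of five punctured $m$-spheres, one for each vertex, glued along $(m-1)$-spheres $\Sigma_q$, one for each edge $q$. Embed $K$ in $N$ so that $q$ crosses $\Sigma_q$ once.

Remove an open ball from each of the five pieces, so that the vertices of $K$ lie on the new boundary spheres. Call the result $X_0$. The \emph{stabilization} $X$ is obtained by attaching two $p$-handles to the boundary sphere at each $O_i$ so as to add a summand $S^p\times S^p$. Let $a_i,b_i$ be the two $p$-spheres of this summand. Up to homotopy, $X_0$ is $K$ with an $(m-1)$-sphere wedged on for each edge, and $X$ has six additional $p$-spheres.

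\subsubsection{The path algebra}

Let $R$ be the homology of the space of paths in $X$ which begin and end at vertices. The product is concatenation, read from left to right. This algebra is freely generated over the vertices by
\begin{itemize}
\item the edges $q$, which are invertible and have degree $0$,
\item loops $\Sigma_q$ of degree $k$ at the initial vertex of $q$,
\item loops $a_i,b_i$ of degree $p-1$ at $O_i$.
\end{itemize}
All degrees are even, so no Koszul signs occur. Put $q^*=q^{-1}\Sigma_q$ and $a_i^*=b_i$. With suitable orientations, the boundary spheres of $X$ represent
\[
\omega_A=\sum_i x_ix_i^*,\qquad \omega_B=\sum_i z_iz_i^*,\qquad
\omega_{O_i}=[a_i,b_i]-x_i^*x_i-z_i^*z_i .
\]
For a vertex $v$ let $L_v=\pi_{>0}(\Omega_vX)\otimes\QQ\subset R$. This is the free Lie algebra on a free $\QQ\Pi$-module. If $\gamma$ is an edge path from $v$ to $w$ and $\xi\in L_w$, we write $\gamma\cdot\xi=\gamma\xi\gamma^{-1}\in L_v$. In this way the $L_v$ form a local system $L$ on $K$. The same notation applies to $X_0$, with $a_i,b_i$ omitted.

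Let $\hAut_\partial(X)$ be the space of homotopy automorphisms which fix the boundary. For $j>0$, an element of $\pi_j\hAut_\partial(X)$ acts on $R$ by a derivation of degree $j$. Samelson products act by commutators. Call a derivation $\delta$ \emph{admissible} if it vanishes on the vertices and on all $\omega_v$, and the elements $\delta(q)q^{-1},\delta(\Sigma_q),\delta(a_i),\delta(b_i)$ lie in $L$.

\begin{lem}\label{hAut}
For even $j>0$, the group $\pi_j\hAut_\partial(X)\otimes\QQ$ is isomorphic to the space of admissible derivations of degree $j$. The same holds for $X_0$.
\end{lem}

\begin{proof}
The space of self-maps which fix only the vertices is a product, with one factor for each edge and each sphere. So its rational homotopy groups are the derivations described above, without the conditions $\delta(\omega_v)=0$. Restriction to $\partial X$ is a fibration over a product of copies of $\Omega^{m-1}X$, and it induces $\delta\mapsto(\delta\omega_v)_v$. The rational $\pi_{j+1}$ of the base is a sum of copies of the part of $L$ of degree $j+m-1$. This degree is odd, so the group is zero.
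\end{proof}

\begin{lem}\label{unique}
Let $\delta,\delta'$ be admissible derivations which agree on the edges. Alternatively, let them be automorphisms of $R$ which preserve $L$ and fix the edges and the $\omega_v$.
\begin{enumerate}
\item[(a)] They send $\sum[a_i,b_i]$ to the same element of $H_0(K;L)$.
\item[(b)] If they agree on all $a_i,b_i$, then they are equal.
\end{enumerate}
\end{lem}

\begin{proof}
The elements $(\delta-\delta')\Sigma_q$ form a $1$-chain of $K$ with coefficients in $L$. The equations $\delta\omega_v=\delta'\omega_v$ say that its boundary is $\pm\sum(\delta-\delta')[a_i,b_i]$. This gives (a). In case (b) the chain is a cycle. Now $L_v$ is contained in the positive part of its enveloping algebra, which is a free $\QQ\Pi$-module. Since $K$ is a graph, this implies $H_1(K;L)=0$. So the chain is zero.
\end{proof}

\subsubsection{Hamiltonians}

For $\xi,\eta\in L_v$ let $\pr{\xi,\eta}$ be the class of $\xi\eta$ in $R/[R,R]$. This pairing is symmetric and satisfies
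\[
\pr{\gamma\cdot\xi,\gamma\cdot\eta}=\pr{\xi,\eta},\qquad \pr{[\xi,\eta],\zeta}=\pr{\xi,[\eta,\zeta]} .
\]
A \emph{Hamiltonian} is a linear combination $F$ of such classes. Using cyclic derivatives, it defines an admissible derivation by
\[
\delta_F(q)=\frac{\partial F}{\partial q^*},\qquad \delta_F(q^*)=-\frac{\partial F}{\partial q},\qquad q\in\{x_i,z_i,a_i\}.
\]
For example, if $F=\pr{qq^*,\xi}$ and $\xi$ does not involve $q^*$, then $\delta_F(q)=\xi q$. The bracket $\{F,G\}=\delta_F(G)$ is antisymmetric and satisfies $[\delta_F,\delta_G]=\delta_{\{F,G\}}$. This is the necklace bracket of \cite{Kon,BL}. Inverting some of the arrows does not affect these identities.

Let $\ft$ be the vector space of Hamiltonians $F$ such that $\delta_F$ comes from $\pi_{>0}\Diff_\partial(X)\otimes\QQ$. It is closed under the bracket.

\subsection{Barbells}\label{s12}

Suppose that $P\cong S^i$ and $Q\cong S^j$ are disjoint spheres with trivial normal bundles in the interior of $X$, where $i,j<m\le i+j$. Suppose that they are joined by an arc whose interior meets neither of them. A regular neighborhood of this \emph{barbell} is the complement of two unlinked discs $D^{m-i-1},D^{m-j-1}$ in $D^m$. Spinning one disc around the other and extending the isotopy gives an element of $\pi_{i+j-m}\Diff_\partial(X)$ supported in this neighborhood \cite{BG1,BG2}. Under this family a small disc transverse to $P$ sweeps out $\pm Q$, and a small disc transverse to $Q$ sweeps out $\pm P$. In each case the swept sphere is attached along the arc. We need these statements only rationally.

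Put
\[
e_i=x_iz_i^{-1},\qquad \alpha_i=x_i\cdot a_i\in L_A,\qquad \beta_i=z_i\cdot b_i\in L_B .
\]

\begin{lem}\label{barbell}
\begin{enumerate}
\item[(a)] Let $Q$ be $a_j$ or $b_j$. Let $P$ be $qq^*$ or $q^*q$ for an edge $q$, or let $P=[a_i,b_i]$ with $i\ne j$. Let $\gamma$ be an edge path from the base point of $P$ to $O_j$, not using $q$ in the first case. Then $F=\pr{P,\gamma\cdot Q}$ lies in $\ft$.
\item[(b)] If $G=\pr{\alpha_i,\alpha_j}$ or $G=\pr{\beta_i,\beta_j}$ with $i\ne j$, then $\{G,\ft\}\subset\ft$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Represent $P$ by $\Sigma_q$ in the first case, and by the sphere which separates off the $i$th summand $S^p\times S^p$ in the second. Join $P$ to $Q$ along $\gamma$. This is a barbell. Let $\delta$ be its derivation, and let $Q'$ be the other one of $a_j,b_j$.

Put the edges and the based $p$-spheres in general position. Then $Q$ is met only by $Q'$, in one point. The sphere $P$ is crossed only by the edge $q$ in the first case, and only by the path from $O_i$ to the spheres $a_i,b_i$ in the second. So, after changing the sign of $\delta$ if necessary, $\delta$ and $\delta_F$ agree on all edges and on all the $p$-spheres except possibly $Q'$. On $Q'$ each takes one of the values $\pm\gamma^{-1}\cdot P$.

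If these two signs were different, Lemma \ref{unique}(a) would make $[\gamma^{-1}\cdot P,Q]$ zero in $H_0(K;L)$. Consider the part of $L$ which is linear in the translates of $Q$. It is a free module on these translates over the tensor algebra on the other generators. Its coinvariants are therefore isomorphic to that tensor algebra, and our element corresponds to $\gamma^{-1}\cdot P\ne0$. So the signs agree, and $\delta=\delta_F$ by Lemma \ref{unique}(b).

(b) Take $G=\pr{\beta_i,\beta_j}$; the other case is the same. The barbell formed by $b_i$ and $b_j$, joined along $z_i^{-1}z_j$, gives a single diffeomorphism. It fixes the edges and all the $p$-spheres except $a_i,a_j$, to which it adds $\pm\delta_G(a_i)$ and $\pm\delta_G(a_j)$. As in (a), the two signs agree. By Lemma \ref{unique}(b) it induces $\exp(\pm\delta_G)$, which makes sense since $\delta_G$ is locally nilpotent. Conjugating by its powers, we see that $\exp(r\{G,-\})F\in\ft$ for all $F\in\ft$ and all integers $r$. This expression is a polynomial in $r$, so its linear coefficient $\{G,F\}$ lies in $\ft$.
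\end{proof}

\subsection{The stable family}\label{s13}

From now on $(i,j,l)$ denotes a permutation of $(1,2,3)$. Define
\[
\sigma=\sum_{r=1}^3 r\,x_rx_r^*\in L_A,\qquad \tau=\sum_{r=1}^3 r\,z_rz_r^*\in L_B,\qquad
c_{ijl}=\frac1{(i-j)(j-l)},
\]
and
\begin{equation}\label{J}
J=\sum_{(i,j,l)}c_{ijl}\,\pr{\sigma,\;e_ie_j^{-1}e_l\cdot\tau}.
\end{equation}
The derivation $\delta_J$ has degree $k$, and $J$ does not involve the $p$-spheres. The paths in \eqref{J} cross the spheres which they join, so the terms of $J$ are not barbells. Nevertheless we have the following.

\begin{prop}\label{stable}
$J\in\ft$.
\end{prop}

\begin{proof}
Consider the Hamiltonians
\begin{align*}
U_{ij}&=\pr{\sigma,e_i\cdot\beta_j},& V_{jl}&=\pr{\tau,e_l^{-1}\cdot\alpha_j},\\
G_{ij}&=\pr{\beta_i,\beta_j},& G'_{jl}&=\pr{\alpha_j,\alpha_l},\\
Y&=\pr{[\alpha_1,\alpha_2],\alpha_3},& Y'&=\pr{[\beta_1,\beta_2],\beta_3},\\
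Z_{ijl}&=\pr{e_l\cdot\tau,[\alpha_i,\alpha_j]},& Z'_{ijl}&=\pr{e_i^{-1}\cdot\sigma,[\beta_l,\beta_j]}.
\end{align*}
Each of the three terms of $U_{ij}$ has the form in Lemma \ref{barbell}(a). For the term $r=i$ we first rewrite
\[
\pr{x_ix_i^*,\,e_i\cdot\beta_j}=\pr{x_i^*x_i,\,z_i^{-1}z_j\cdot b_j}.
\]
So $U_{ij}\in\ft$. In the same way $V_{jl}$, $\pr{\sigma,\alpha_i}$ and $\pr{\tau,\beta_l}$ lie in $\ft$. Next,
\[
Y=-\{G'_{12},\pr{[a_1,b_1],x_1^{-1}x_3\cdot a_3}\},\qquad
Y'=-\{G_{12},\pr{[a_1,b_1],z_1^{-1}z_3\cdot b_3}\}
\]
lie in $\ft$ by Lemma \ref{barbell}. Hence so do
\[
Z_{ijl}=\pm\{\pr{\tau,\beta_l},Y\},\qquad Z'_{ijl}=\pm\{\pr{\sigma,\alpha_i},Y'\}.
\]

To compute further brackets, note that $\{F,G\}$ is the variation of $G$ under $q\mapsto\partial F/\partial q^*$ minus the variation of $F$ under $q\mapsto\partial G/\partial q^*$. Here $q$ runs over the $x_r,z_r,a_r$, and the starred generators are held fixed. For a Hamiltonian $\pr{\sigma,\xi}$ with $\xi$ not involving the $x_r^*$, the variation of the edges is $x_r\mapsto r\xi x_r$. It sends
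\[
\alpha_r\mapsto r[\xi,\alpha_r],\qquad e_r\cdot\tau\mapsto r[\xi,e_r\cdot\tau].
\]
Similarly, $\pr{\tau,\eta}$ gives $\beta_r\mapsto r[\eta,\beta_r]$ and $e_r^{-1}\cdot\sigma\mapsto r[\eta,e_r^{-1}\cdot\sigma]$. Put
\begin{gather*}
I_{ijl}=\pr{e_l\cdot\tau,[e_i\cdot\beta_j,\alpha_j]},\qquad
I'_{ijl}=\pr{e_i^{-1}\cdot\sigma,[e_l^{-1}\cdot\alpha_j,\beta_j]},\\
W_l=\pr{[\alpha_i,\alpha_j],\,e_l\cdot[\beta_i,\beta_j]}.
\end{gather*}
The last expression is unchanged when $i$ and $j$ are exchanged. We obtain
\begin{align*}
\{U_{ij},V_{jl}\}&=\pr{\sigma,e_ie_j^{-1}e_l\cdot\tau}+(j-l)I_{ijl}+(i-j)I'_{ijl},\\
\{G_{ij},Z_{ijl}\}&=I_{ijl}-I_{jil}-(i-j)W_l,\\
\{G'_{jl},Z'_{ijl}\}&=I'_{ilj}-I'_{ijl}+(j-l)W_i,\\
\{Y',Y\}&=W_1+W_2+W_3 .
\end{align*}
The three terms on the right of the first line come from varying $a_j$, the $x_r$ and the $z_r$. In the second line they come from $a_i$, $a_j$ and the $z_r$. In the third line they come from $a_j$, $a_l$ and the $x_r$.

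Write $I=\sum I_{ijl}/(i-j)$, $I'=\sum I'_{ijl}/(j-l)$ and $W=W_1+W_2+W_3$. Summing over the six permutations gives
\begin{gather*}
\sum c_{ijl}\{U_{ij},V_{jl}\}=J+I+I',\\
\sum\frac{\{G_{ij},Z_{ijl}\}}{i-j}=2I-2W,\qquad
\sum\frac{\{G'_{jl},Z'_{ijl}\}}{j-l}=2W-2I'.
\end{gather*}
The three left sides and $W=\{Y',Y\}$ lie in $\ft$. Therefore so do $I$, $I'$ and $J$.
\end{proof}

\subsection{Destabilization}\label{s14}

\begin{thm}\label{phi}
There is an element $\phi\in\pi_k\Diff_\partial(X_0)$ whose derivation is $d\,\delta_J$ for some integer $d\ne0$.
\end{thm}

We extend $\phi$ by the identity over the five balls and also regard it as an element of $\pi_k\Diff(N)$.

For the proof we tensor all homotopy groups with $\QQ$. By Proposition \ref{stable} there is a class $\Phi\in\pi_k\Diff_\partial(X)$ with derivation $\delta_J$. It suffices to show that $\Phi$ comes from $X_0$. We do this first for the block diffeomorphism groups $\widetilde{\Diff}_\partial$.

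\begin{lem}\label{block}
The image of $\Phi$ in $\pi_k\widetilde{\Diff}_\partial(X)$ comes from $\pi_k\widetilde{\Diff}_\partial(X_0)$.
\end{lem}

\begin{proof}
Since $J$ does not involve the $p$-spheres, $\delta_J$ restricts to an admissible derivation for $X_0$ and vanishes on all $a_i,b_i$. By Lemma \ref{hAut}, the image of $\Phi$ in $\pi_k\hAut_\partial(X)$ therefore comes from a class $\Phi_0\in\pi_k\hAut_\partial(X_0)$.

Let $\mathcal S(X)=\hAut_\partial(X)/\widetilde{\Diff}_\partial(X)$. By surgery theory \cite[\S\S10,\,17A]{Wall}, the higher homotopy groups of $\mathcal S(X)$ are those of the homotopy fiber of the surgery obstruction map on $\Map_*(X/\partial X,G/O)$. This description is natural for codimension $0$ embeddings. The manifolds $X_0$ and $X$ have the same fundamental group, hence the same $L$-groups. There is a cofibration $\bigvee^6S^p\to X/\partial X\to X_0/\partial X_0$. So
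\[
\pi_{k+1}(\mathcal S(X),\mathcal S(X_0))\cong\pi_{k+1+p}(G/O)^6 .
\]
This is rationally zero, because $k+1+p=3p-1\equiv2\pmod 4$.

Thus $\mathcal S(X_0)\to\mathcal S(X)$ is injective on $\pi_k$ and surjective on $\pi_{k+1}$. By injectivity, $\Phi_0$ lifts to $\pi_k\widetilde{\Diff}_\partial(X_0)$. The image of the lift differs from $\Phi$ by an element of $\pi_{k+1}\mathcal S(X)$. By surjectivity, we can change the lift to remove this difference.
\end{proof}

Let $P\subset X$ be the union of the six $p$-handles, viewed as thickenings of their $p$-dimensional cocores. Let $\Emb(P,X)$ be the space of embeddings which are the identity on $P\cap\partial X$. There is a fibration sequence
\begin{equation}\label{fib}
\Diff_\partial(X_0)\to\Diff_\partial(X)\to\Emb(P,X).
\end{equation}
Let $\mathcal E$ be the homotopy fiber, over the inclusion, of the map from $\Emb(P,X)$ to the space of block embeddings. The remaining obstruction lies in $\pi_k\mathcal E$.

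\begin{lem}\label{parity}
$\pi_k\mathcal E\otimes\QQ=0$.
\end{lem}

\begin{proof}
Let $\Wh$ denote the smooth Whitehead spectrum. It is a summand of $A$-theory, and it deloops the stable $h$-cobordism space \cite{WJR}. We use the following theorem of Mu\~noz-Ech\'aniz \cite[Theorem A]{ME}, with the stable range of Goodwillie, Krannich and Kupers \cite[Theorem A]{GKK}. If $P$ has handle dimension $p\le m-3$ relative to $P\cap\partial X$, then there is a $(2m-p-5)$-connected map
\[
\mathcal E\to\Omega^\infty(\mathbf{CE}_{hC_2}),\qquad\text{where }\ \pi_j\mathbf{CE}=\pi_{j+2}(\Wh(X),\Wh(X_0)).
\]
We have $2m-p-5=3p-5>k$. So $\pi_k\mathcal E\otimes\QQ$ is a quotient of $\pi_m(A(X),A(X_0))\otimes\QQ$.

The inclusion $X_0\subset X$ is $2$-connected. By Goodwillie's theorem \cite{Goo}, the last group is the relative cyclic homology $HC_{m-1}$ of the rational chain algebras of the loop spaces. Both spaces are wedges of spheres. So each chain algebra is quasi-isomorphic to its homology, which is a free product of $\QQ\Pi$ with a tensor algebra on generators of even degree.

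Grade such an algebra by word length in these generators. In positive length Connes' operator $S$ vanishes, which gives exact sequences $0\to HC_{i-1}\to HH_i\to HC_i\to0$, where $i$ is the homological degree. Since $\Pi$ is free, $HH_i=0$ for $i\ge2$. So in positive length the cyclic homology is just the space of cyclic words. The relative cyclic homology is therefore spanned by the cyclic words which contain some $a_i$ or $b_i$. These all have even degree, whereas $m-1$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{phi}]
By Lemma \ref{block}, the restriction of $\Phi$ to $P$ is trivial as a family of block embeddings. So its class in $\pi_k\Emb(P,X)$ comes from $\pi_k\mathcal E$, and it is zero by Lemma \ref{parity}. By \eqref{fib}, $\Phi$ comes from $\pi_k\Diff_\partial(X_0)\otimes\QQ$. Now clear denominators.
\end{proof}

\section{Negative curvature}\label{sec2}

Let $\Pi$ act on the Poincar\'e ball $D^n$ as an orientation preserving classical Schottky group with limit set $\Lambda$. We identify $C$ with $(D^n\setminus\Lambda)/\Pi$. Then the universal cover of $N$ is $S^m\setminus\Lambda$, and $\Lambda$ is the space of ends of the universal cover of $K$. For $g\ne1$ in $\Pi$, let $g^+$ and $g^-$ be its attracting and repelling fixed points, and let $\Fix(g)=\{g^+,g^-\}$.

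\subsection{Linking numbers}\label{s21}

\subsubsection{Definition}

A \emph{divisor} is a finite linear combination $D$ of points of $\Lambda$ whose coefficients add up to zero. We denote its support by $|D|$. Let $\psi:S^k\to\Map(N,N)$ be a family in the component of the identity. It lifts uniquely to a family of $\Pi$-equivariant self-maps of $S^m\setminus\Lambda$. This lift extends by the identity on $\Lambda$ to a continuous map $\bar\psi:S^k\times S^m\to S^m$.

Given divisors $D,D'$ with disjoint supports, choose a $1$-chain $\lambda$ in $S^m\setminus|D|$ with boundary $D'$. Since the endpoints of $\lambda$ do not move, $\bar\psi(S^k\times\lambda)$ is an $(m-1)$-cycle in $S^m\setminus|D|$. Let
\[
\ell_\psi(D,D')\in\QQ
\]
be its linking number with $D$. This is independent of $\lambda$, because $S^m\setminus|D|$ is simply connected. It is bilinear in $D,D'$. It depends only on the homotopy class of $\psi$, and is additive in that class.

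For $f,g\in\Pi$ with $\Fix(f),\Fix(g),\Fix(f^{-1}g)$ pairwise disjoint, put
\[
D_1(g)=f^+-g^+,\qquad D_2(g)=f^--(f^{-1}g)^+,\qquad \Theta_\psi(f,g)=\ell_\psi(D_1(g),D_2(g)).
\]

\subsubsection{Calculation for $\phi$}

Ignore the vertices $O_i$. The universal cover of $K$ is then a trivalent tree in which the lifts of $e_i$ have \emph{color} $i$. Starting from a fixed lift $\emptyset$ of $A$, we name the vertices by words in $1,2,3$ without immediate repetitions. Even words lie over $A$ and odd words over $B$. The even words also name the elements of $\Pi$, and infinite words name the points of $\Lambda$. Set
\begin{equation}\label{fg}
f=12,\qquad g=13,\qquad g'=1232,\qquad\text{so that}\quad f^{-1}g=23,\quad f^{-1}g'=32 .
\end{equation}

\begin{lem}\label{values}
$\Theta_\phi(f,g)=\pm d$ and $\Theta_\phi(f,g')=0$.
\end{lem}

\begin{proof}
Identify a difference $D$ of two points of $\Lambda$ with the line in the tree which runs from the negative point to the positive one. If this line enters a vertex $w$ by color $r$ and leaves it by color $r'$, put $D(w)=r'-r$. If it misses $w$, put $D(w)=0$. Up to one overall sign, $D(w)$ is the linking number of $D$ with the lift of $\sigma$ or $\tau$ at $w$.

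By \eqref{J} we have $\delta_J(x_r)=r\xi x_r$ and $\delta_J(z_r)=r\eta z_r$, where
\[
\xi=\sum c_{ijl}\,e_ie_j^{-1}e_l\cdot\tau,\qquad \eta=\sum c_{ijl}\,(e_ie_j^{-1}e_l)^{-1}\cdot\sigma .
\]
So the cycle swept out by a line $D'$ under $\phi$ is $d$ times the sum, over the vertices $w$ of $D'$, of $D'(w)$ times the lift of $\xi$ or $\eta$ at $w$. The vertices far out on $D'$ contribute cycles which lie in small balls disjoint from $|D|$. Therefore
\[
\ell_\phi(D,D')=\pm d\sum_{(w,w')}c_{ijl}\,\bigl(D(w)D'(w')+D(w')D'(w)\bigr).
\]
The sum is over pairs with $w$ over $A$ and $w'$ over $B$ such that the path from $w$ to $w'$ has three edges, with distinct colors $i,j,l$ in this order.

In both of our cases the two lines are at distance $2$ from each other. The line $D_1(g)$ runs through $13,1,12$ and $D_2(g)$ runs through $23,2,21$. The line $D_1(g')$ runs through $123,12,121$ and $D_2(g')$ runs through $3,\emptyset,2$. In each case four pairs of vertices are at distance $3$, and two of them have distinct colors. They are listed below, with the values at $w$ and $w'$ of the lines through these vertices.
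\[
\begin{array}{c|cc|c|c|cc|c}
 & w & w' & ijl & c_{ijl} & \text{at } w & \text{at } w' & \text{product}\\ \hline
g & 23 & 1 & 321 & 1 & 1 & -1 & -1\\
g & 13 & 2 & 312 & -1/2 & 2 & -2 & 2\\ \hline
g' & \emptyset & 123 & 123 & 1 & -1 & 1 & -1\\
g' & 12 & 3 & 213 & -1/2 & -2 & 1 & 1
\end{array}
\]
The sums are $1$ and $0$.
\end{proof}

\subsection{Families which extend}\label{s22}

\begin{prop}\label{extend}
Let $\psi$ be the restriction to $N$ of a based family $\Psi:S^k\to\Homeo(C)$. Let $f,g,g'\in\Pi$ be distinct and nontrivial, and suppose that the sets
\[
F_1=\Fix(f),\quad F_2=\Fix(g)\cup\Fix(g'),\quad F_3=\Fix(f^{-1}g)\cup\Fix(f^{-1}g')
\]
are pairwise disjoint. Then $\Theta_\psi(f,g)=\Theta_\psi(f,g')$.
\end{prop}

The elements \eqref{fg} satisfy these hypotheses. So Theorem B follows from this proposition and Lemma \ref{values}. The rest of this subsection is the proof of the proposition.

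\subsubsection{A disc bundle}

The family $\Psi$ lifts to a family of equivariant homeomorphisms of $D^n$ which fix $\Lambda$ pointwise. Use it as a clutching function to form a disc bundle $\DD\to S^{k+1}$ with a fiberwise action of $\Pi$. The total space is an oriented topological manifold of dimension $2n-2$. Denote its interior by $\DD^\circ$. Each point of $\Lambda$ gives a section of $\partial\DD$, and we use the same letter for a subset of $\Lambda$ and the union of its sections.

By the Alexander trick we may identify $\DD$ with the fiberwise cone on $\partial\DD$, in such a way that the cone structure on one chosen fiber is that of the Poincar\'e ball. We write $[0,y]$ for the radial segment from the cone point to $y$. This structure need not be $\Pi$-invariant.

For a closed set $\Delta\subset\DD^\circ$ let $H^*_\Delta=H^*(\DD^\circ,\DD^\circ\setminus\Delta)$. If $\Delta\cap\Delta'$ is compact, then cup product and evaluation on the fundamental class give a pairing
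\[
H^{n-1}_\Delta\times H^{n-1}_{\Delta'}\to\QQ,\qquad (u,u')\mapsto u\cdot u' .
\]
Say that $\Delta$ \emph{ends in} a finite set $F\subset\Lambda$ if its closure meets $\partial\DD$ only in $F$. A class $u\in H^{n-1}_\Delta$ then gives a class in $H^{n-1}(\DD,\partial\DD\setminus F)$. Restricting this to the boundary of the chosen fiber gives a divisor in $H^m(S^m,S^m\setminus F)=\QQ^F$. We call it the \emph{divisor of $u$}.

\begin{lem}\label{pairing}
Suppose that $\Delta,\Delta'$ end in disjoint sets $F,F'$, and that $u\in H^{n-1}_\Delta$ and $u'\in H^{n-1}_{\Delta'}$ have divisors $D,D'$. Then $u\cdot u'=\pm\ell_\psi(D,D')$, with a universal sign.
\end{lem}

\begin{proof}
Since $H^{n-1}(\DD)=0$, the class $u$ is the coboundary of some $\bar u\in H^{m-1}(\partial\DD\setminus F)$. On a fiber, $\bar u$ is linking with $D$. The restriction of $u'$ to $\partial\DD$ is dual to the cycle $D'\times S^{k+1}$. So $u\cdot u'$ is, up to sign, the value of $\bar u$ on this cycle. Choose a chain $\lambda$ in $S^m\setminus F$ with boundary $D'$, and take its product with each of the two hemispheres. This gives a homology from $D'\times S^{k+1}$ to $\pm\bar\psi(S^k\times\lambda)$.
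\end{proof}

\subsubsection{Three points in a fiber}

Let $\mathcal C$ be the manifold of triples $(y_1,y_2,y_3)$ of distinct points in the same fiber of $\DD^\circ$. For $i\ne j$ the set
\[
P_{ij}=\{y_i\in[0,y_j]\}\subset\mathcal C
\]
is a properly embedded submanifold of codimension $n-1$, with boundary $\{y_i=0\}$. Orient it so that this boundary has the coorientation of the zero section. Then $P_{ij}-P_{il}$ is a Borel--Moore cycle. Let $u(y_i;y_j,y_l)$ be the dual cohomology class, of degree $n-1$ and with support in $P_{ij}\cup P_{il}$. On configurations of four points we have
\begin{equation}\label{add}
u(y_1;y_2,y_3)-u(y_1;y_2,y_4)=u(y_1;y_4,y_3),
\end{equation}
as classes supported on the union of the three sets involved.

\begin{lem}\label{three}
The product $u(y_1;y_2,y_3)\,u(y_2;y_1,y_3)$ vanishes as a class supported on the intersection of the two supports.
\end{lem}

\begin{proof}
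That intersection consists of the triples with $y_1,y_2\in[0,y_3]$. It has two components, according to the order of $y_1$ and $y_2$ on the segment. Each is the product of $\{y_3\ne0\}$ with
\[
\{0\le r_1<r_2<1\}\cong[0,1)\times(0,1).
\]
The factor $[0,1)$ makes all Borel--Moore homology vanish. By duality, there is no cohomology with this support.
\end{proof}

\subsubsection{Proof of Proposition \ref{extend}}

The group $\Pi$ acts freely on $\DD^\circ$. So we can pull back to $\DD^\circ$ the classes
\[
u_1=u(y;fy,gy),\qquad u_2=u(fy;y,gy),
\]
and the classes $u_1',u_2'$ defined with $g'$ in place of $g$.

For $h\ne1$ the set $\Delta(h)=\{y: y\in[0,hy]\}$ ends in $\Fix(h)$. Indeed, if $y$ tends to a boundary point within this set, then $hy$ tends to the same point. Regard $u_1,u_1'$ as supported on $\Delta_1$ and $u_2,u_2'$ as supported on $\Delta_2$, where
\[
\Delta_1=\Delta(f)\cup\Delta(g)\cup\Delta(g'),\qquad
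\Delta_2=f^{-1}\bigl(\Delta(f^{-1})\cup\Delta(gf^{-1})\cup\Delta(g'f^{-1})\bigr).
\]
These sets end in $F_1\cup F_2$ and $F_1\cup F_3$ respectively. Near $F_1$ they are given by the conditions $y\in[0,fy]$ and $fy\in[0,y]$, which exclude each other. So $\Delta_1\cap\Delta_2$ is compact. By Lemma \ref{three},
\begin{equation}\label{zero}
0=u_1\cdot u_2-u_1'\cdot u_2'=(u_1-u_1')\cdot u_2+u_1'\cdot(u_2-u_2').
\end{equation}

We next find the divisors. In the chosen fiber, a point $y$ of $\Delta(h)$ satisfies $d(h^{-1}0,y)=d(0,hy)>d(0,y)$. The half-space defined by this inequality does not have $h^-$ in its closure. So in this fiber $\Delta(h)$ can reach the boundary only at $h^+$. The chain which it carries has boundary the point $0$, with multiplicity one. It therefore also has multiplicity one at $h^+$. It follows that, with a common sign, the divisor of $u_1$ is $f^+-g^+=D_1(g)$ and that of $u_2$ is
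\[
f^{-1}\bigl(f^--(gf^{-1})^+\bigr)=D_2(g).
\]
The same holds for $g'$.

By \eqref{add}, the class $u_1-u_1'$ comes from a class whose support ends in $F_2$, and $u_2-u_2'$ from one whose support ends in $F_3$. So Lemma \ref{pairing} applies to both terms on the right of \eqref{zero}. It gives
\[
0=\ell_\psi\bigl(D_1(g)-D_1(g'),\,D_2(g)\bigr)+\ell_\psi\bigl(D_1(g'),\,D_2(g)-D_2(g')\bigr).
\]
By bilinearity the right side is $\Theta_\psi(f,g)-\Theta_\psi(f,g')$.\qed

\subsection{Construction of the bundle}\label{s23}

Let $\Gamma_0$ be a torsion-free, orientation preserving, cocompact arithmetic lattice of simplest type acting on $\HH^n$. High powers of two elements with disjoint axes generate a classical Schottky subgroup, which we take as $\Pi$. Outside a compact set, $\HH^n/\Pi$ is $N\times[r_0,\infty)$ with a metric
\[
dr^2+e^{2r}h_r .
\]
Here $h_r$ converges smoothly to a metric on $N$ as $r\to\infty$, and its $r$-derivatives tend to zero.

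Represent $\phi$ by a smooth family $\phi_b$, $b\in S^k$, with $\phi_{b_0}=\mathrm{id}$. Let $\chi:[0,1]\to[0,1]$ be a smooth function equal to $0$ near $0$ and to $1$ near $1$. For large $\rho$, replace $h_r$ on the interval $[\rho,2\rho]$ by
\[
h_r^b=(1-\chi(r/\rho-1))\,h_r+\chi(r/\rho-1)\,\phi_b^*h_r .
\]

\begin{lem}\label{metric}
For $\rho$ large, the metric $dr^2+e^{2r}h^b_r$ on $N\times[\rho,2\rho]$ has sectional curvature within $\epsilon$ of $-1$ for every $b$, and the level sets of $r$ are strictly convex.
\end{lem}

\begin{proof}
This is the estimate of \cite{FJ,FO}. The metrics $h^b_r$ stay in a compact set. Their first two $r$-derivatives tend to zero as $\rho\to\infty$, uniformly and in the $C^\infty$ topology on $N$. So the shape operators of the level sets tend to the identity, and their derivatives tend to zero. The intrinsic curvature of the level sets is $O(e^{-2\rho})$. The Gauss, Codazzi and Riccati equations give the claim.
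\end{proof}

Fix such a $\rho$, and now identify $C$ with the compact part $\{r\le2\rho\}$ of $\HH^n/\Pi$. Geometrically finite subgroups of $\Gamma_0$ are separable \cite{BHW}. By Scott's criterion \cite{Sco}, there is then a subgroup $\Gamma\supset\Pi$ of finite index such that a neighborhood of $C$ embeds in $M=\HH^n/\Gamma$. Let $M'$ be the closure of $M\setminus C$, and put
\[
M_b=C\cup_{\phi_b}M' .
\]
We give $C$ the modified metric and $M'$ the hyperbolic metric. Near $\partial C$ the gluing map $\phi_b\times\mathrm{id}$ is an isometry. So the $M_b$ are the fibers of a smooth bundle $E\to S^k$ with $M_{b_0}=M$, and $E$ satisfies part (1) of Theorem A.

The handlebody $C$ is aspherical, and the pair $(C\times S^k,\,N\times S^k\cup C\times b_0)$ is $2$-connected. So $\phi_b$ extends to a family of self-maps of $C$ which is the identity for $b=b_0$. Together with the identity of $M'$ this gives a family of homotopy equivalences
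\[
\kappa_b:M_b\to M,\qquad \kappa_b(C)\subset C,\quad \kappa_b|M'=\mathrm{id},\quad\kappa_b|\partial C=\phi_b .
\]

\subsection{Proof of Theorem A}\label{s24}

The pull-back of $E$ along a map of degree $j$ is the bundle obtained in the same way from $j\phi$. By Theorem B it therefore suffices to prove the following, for any family $\phi$.

\begin{prop}
If $E$ is topologically trivial, then $\phi$ is homotopic as a family of maps to the restriction of an element of $\pi_k\Homeo(C)$.
\end{prop}

\begin{proof}
Let $t_b:M_b\to M$ be a continuous family of homeomorphisms. We may assume that $t_{b_0}=\mathrm{id}$. Since $S^k$ is simply connected, $t_b$ and $\kappa_b$ lift to continuous families of $\Gamma$-equivariant maps
\[
\tilde t_b,\ \tilde\kappa_b:\widetilde M_b\to\HH^n
\]
which are the identity for $b=b_0$. By compactness, these are quasi-isometries with uniform constants, at uniformly bounded distance from each other.

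Let $\widetilde C\subset\widetilde M_b$ be the lift of $C$ with stabilizer $\Pi$. It is convex by Lemma \ref{metric}. So the outward normal geodesic rays $\gamma_{b,y}$, for $y\in\partial\widetilde C$, foliate the complement of its interior. Their endpoints correspond bijectively to the ideal points outside the limit set of $\Pi$. The paths $\tilde t_b\gamma_{b,y}$ are uniform quasi-geodesics in $\HH^n$. So their endpoints depend continuously on $(b,y)$, and for each $b$ they run bijectively through $S^m\setminus\Lambda$. Using $\tilde t_b$ on $\widetilde C$ and these paths outside it, and dividing by $\Pi$, we obtain a continuous family of homeomorphisms
\[
\Psi_b:\ C\cup N\times[0,\infty]\longrightarrow(D^n\setminus\Lambda)/\Pi .
\]
Identify the source with the target by $\Psi_{b_0}$. Then $\Psi$ is a based family of homeomorphisms of a copy of $C$. Let $\psi$ be its restriction to the boundary.

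The path $\tilde\kappa_b\gamma_{b,y}$ starts at $\tilde\phi_b(y)$ and has the same endpoint as $\tilde t_b\gamma_{b,y}$. It avoids the interior of $\widetilde C$, since $\tilde\kappa_b$ takes each lift of $C$ or of $M'$ into the corresponding lift in $\HH^n$. Dividing by $\Pi$, these paths give a homotopy from $\phi$ to $\psi$ through families of maps into $N\times[0,\infty]$. Projecting to $N$ completes the proof.
\end{proof}

\end{document}
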